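\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Joyce conjectured that Lagrangian mean curvature flow can be continued through its singularities by surgeries, and that it then breaks a Lagrangian into special Lagrangians according to its Harder-Narasimhan filtration. We construct this flow for almost calibrated $O_n(\R)$ invariant spheres in $A_m$ Milnor fibers of any dimension $n\geq2$, with any invariant K\"ahler form. It pinches and opens necks, exists for all time, and is unique among invariant flows. It converges to a chain of special Lagrangian spheres that depends only on the Hamiltonian isotopy class. For almost every member of a suitable one parameter family through any given sphere, the surgeries occur at a discrete set of times. As an application, we prove the Thomas-Yau flow conjecture for these spheres.
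\end{abstract}

\title[Mean curvature flow with surgeries in Milnor fibers]{Lagrangian mean curvature flow with surgeries in Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a K\"ahler manifold of complex dimension $n$, with K\"ahler form $\omega$ and complex structure $J$, and suppose $X$ carries a nowhere vanishing holomorphic $n$-form $\Omega$. The restriction of $\Omega$ to an oriented Lagrangian submanifold $\Lambda$ has the form $e^{i\theta}|\Omega|$, where $|\Omega|$ is a volume form on $\Lambda$. The function $\theta$ is the \emph{phase}. One says $\Lambda$ is \emph{positive} if $|\theta|<\pi/2$, and \emph{special} if $\theta$ is constant. A path of Lagrangians \emph{moves by mean curvature} if its normal velocity is $J\nabla\theta$. When $\Omega$ has constant norm, so the metric is Ricci-flat, this is the usual mean curvature flow. Otherwise, it is the generalized flow of~\cite{behrndt}.

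Thomas and Yau~\cite{thomas-yau} proposed to obtain special Lagrangians as limits of this flow. In general, the flow becomes singular in finite time~\cite{neves}. Joyce~\cite[Section~3.2]{joyce} conjectured that it nevertheless has a unique continuation for all time, if one allows immersed Lagrangians with bounding cochains and performs surgeries at a discrete set of times. Two of his surgeries are relevant here~\cite[Sections~3.4-3.5]{joyce}. In a \emph{neck pinch}, an $(n-1)$-sphere shrinks to a point and leaves behind a double point. The double point enters the bounding cochain with a Novikov exponent $\lambda$, which changes at a rate equal to the difference between the phases of the two sheets. If $\lambda$ returns to zero, the neck may \emph{open} again. As $t\to\infty$, the flow should converge to a union of special Lagrangians representing the Harder-Narasimhan filtration of the initial Lagrangian.

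We take up this conjecture in the examples that Thomas and Yau used to test theirs. Throughout, $n\geq2$, and $f$ is a complex polynomial of degree $m+1$ without multiple roots. Set
\[
M^n=\{z_1^2+\cdots+z_n^2=f(\zeta)\}\subset\C^{n+1},\qquad \Omega=\frac{dz_1\wedge\cdots\wedge dz_n}{f'(\zeta)},
\]
and let $\omega$ be \emph{any} K\"ahler form on $M^n$ that is invariant under the action of $O_n(\R)$ on the variables $z_j$. Each embedded arc joining two roots of $f$ and avoiding the others determines an invariant Lagrangian sphere, called a \emph{matching sphere}. Let $\cO$ be a path component of the space of positive matching spheres. Paths in $\cO$ are Hamiltonian isotopies. Rotating $\zeta$ multiplies $\Omega$ by a unit constant, so our results cover all almost calibrated matching spheres.

By a \emph{chain} we mean a finite sequence of positive matching spheres, such that consecutive spheres meet transversally at one point and the rest are disjoint. The two spheres through a double point $q$ come with an ordering $(\Lambda_q^-,\Lambda_q^+)$ for which $q$ has Floer degree one. Their phases at $q$ are denoted by $\theta_q^-,\theta_q^+$. A chain is \emph{in $\cO$} if the connected sum of its spheres is. It is \emph{weighted} if each double point is assigned a number $\lambda_q\geq0$. Section~\ref{sec:chains} describes these objects explicitly, and Definition~\ref{dfn:flow} gives the precise meaning of a flow with surgeries. We prove three theorems.

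\begin{thm}\label{thm:flow}
For every $\Lambda_0\in\cO$, there is a unique flow with surgeries $(\Lambda_t,\lambda(t))$, $t\in[0,\infty)$, starting from $\Lambda_0$. It has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{flowa} The $\Lambda_t$ are Lagrangian integral cycles depending continuously on $t$, and the weights are continuous. The oscillation of the phase and the integral $\int_{\Lambda_t}|\Omega|$ are nonincreasing.
\item\label{flowb} There is a closed nowhere dense set $\Sigma\subset(0,\infty)$ such that on each component of its complement, $\Lambda_t$ is a weighted chain in $\cO$. Each of its spheres moves smoothly by mean curvature, and
\[
\dot\lambda_q=\theta_q^+-\theta_q^-.
\]
\item\label{flowc} At each time in $\Sigma$, a neck shrinks to, or opens from, a point of weight zero.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:limit}
There is a unique chain $\Lambda_\infty$ in $\cO$ that consists of special Lagrangians and satisfies
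\begin{equation}\label{eq:HN}
\theta_q^+\geq\theta_q^-\qquad\text{at every double point }q.
\end{equation}
For every $\Lambda_0\in\cO$, the flow with surgeries converges to $\Lambda_\infty$ in the flat norm, and at each double point of $\Lambda_\infty$ we have $\lambda_q(t)=(\theta_q^+-\theta_q^-)t+O(\sqrt t)$. If all the inequalities~\eqref{eq:HN} are strict, then $\Sigma$ is bounded and each sphere converges smoothly.
\end{thm}

Call a smooth path $(\Lambda^s)$ in $\cO$ \emph{monotone} if it is generated by Hamiltonians $H_s:\Lambda^s\to\R$ that are Morse functions with exactly two critical points.

\begin{thm}\label{thm:generic}
Every sphere in $\cO$ lies on a monotone path. If $(\Lambda^s)$ is a monotone path, then for almost every $s$ the flow starting from $\Lambda^s$ has only finitely many singular times in each bounded interval. If the inequalities~\eqref{eq:HN} are strict, then for almost every $s$ it has finitely many singular times altogether.
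\end{thm}

Condition~\eqref{eq:HN} is the geometric form of the Harder-Narasimhan property. Indeed, by~\cite{khovanov-seidel,seidel}, the connected sum of a chain is represented in the Fukaya category by a twisted complex with an arrow $\Lambda_q^-\to\Lambda_q^+$ for each double point. By~\eqref{eq:HN}, the spheres whose phase exceeds a given number form a subcomplex. So ordering the spheres by phase gives the Harder-Narasimhan filtration for any stability condition in which special Lagrangian spheres are semistable with their given phases. See~\cite{ikeda,thomas} for such stability conditions. Our proofs make no use of Floer theory.

Write $Z(\Lambda)=\int_\Lambda\Omega$. The hypotheses of the next statement are the conditions (7.1) and (7.2) of~\cite[Conjecture~7.3]{thomas-yau}, required only for decompositions into positive matching spheres.

\begin{cor}\label{cor:TY}
Let $\Lambda_0\in\cO$ have phase $\theta_0$. Suppose every chain $\Lambda'\cup\Lambda''$ of two spheres in $\cO$ satisfies at least one of the following.
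\begin{enumerate}[label=(\alph*)]
\item The numbers $\arg Z(\Lambda'),\arg Z(\Lambda'')$ do not both lie in $(\min\theta_0,\max\theta_0)$.
\item $\int_{\Lambda_0}|\Omega|\leq|Z(\Lambda')|+|Z(\Lambda'')|$.
\end{enumerate}
Then the mean curvature flow of $\Lambda_0$ is smooth for all time and converges smoothly to a special Lagrangian in $\cO$.
\end{cor}

Without such hypotheses, both kinds of surgery do occur.

\begin{prop}\label{prop:open}
Let $q$ be a double point of a chain in $\cO$. For a nonempty open set of $\Lambda_0\in\cO$, the flow pinches a neck at $q$. If $q\notin\Lambda_\infty$, this neck opens again at a later time.
\end{prop}

Thomas and Yau~\cite[Theorem~7.6]{thomas-yau} proved a version of Corollary~\ref{cor:TY} for a particular metric that is not Ricci-flat, assuming a stronger bound on the phase. In dimension two, Lotay and Oliveira proved it for the Gibbons-Hawking metrics~\cite{LO1}. Their subsequent paper~\cite{LO2} is the closest precedent for our theorems. There, again for $n=2$, the flow is continued through finitely many neck pinches to a chain of special Lagrangians. A pinched neck stays closed in their flow, and the phases of the limit are shown to be ordered under an additional hypothesis on the initial phase. Individual neck pinches are studied in~\cite{LSS,stolarski-su,szekelyhidi,wood}, and the opening of a neck for short time in~\cite{begley-moore}. To our knowledge, the flow has not previously been followed in dimension $n\geq3$ from an arbitrary member of a Hamiltonian isotopy class of invariant positive spheres to its decomposition. Uniqueness in the presence of neck openings appears to be new also for $n=2$.

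We stress what is not proved. All our Lagrangians are invariant and positive. We do not know whether $\Sigma$ is discrete for \emph{every} initial condition. Unlike~\cite{LO2}, we do not identify the blowup limits at singular times.

The main idea is taken from the work of Solomon and Yuval~\cite{solomon-yuval} on geodesics, which builds on~\cite{shapere-vafa}. They show that all spheres in $\cO$ are transverse to a single foliation, and that the symplectic area swept along its leaves is a flat coordinate on $\cO$. In this coordinate, mean curvature flow is a scalar conservation law. Our observation is that Joyce's exponents $\lambda_q$ are atoms of the same area measure. So the flow, its surgeries and its bounding cochain together solve one obstacle problem, which obeys a comparison principle. To solve it, we use the $L^1$ theory of B\'enilan and Crandall-Liggett~\cite{benilan,crandall-liggett} and a time discretization as in~\cite{alt-luckhaus}. Convergence follows from a variant of Solomon's convex functional~\cite{solomon}. The use of monotone families to obtain generic regularity is in the spirit of~\cite{CCMS,FRS}.

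Section~\ref{sec:background} recalls matching spheres and the horizontal foliation. In Section~\ref{sec:chains} we describe chains as graphs in a slit strip and define their area measures. Sections~\ref{sec:comparison}-\ref{sec:regularity} treat comparison, existence and regularity, and end with the proof of Theorem~\ref{thm:flow}. Theorem~\ref{thm:limit} and Corollary~\ref{cor:TY} are proved in Section~\ref{sec:limit}. Theorem~\ref{thm:generic} and Proposition~\ref{prop:open} are proved in Section~\ref{sec:times}.

\section{Background}\label{sec:background}

\subsection{Matching spheres}

Let $M^1=\{z^2=f(\zeta)\}$, and define
\[
\Phi:M^1\times S^{n-1}\to M^n,\qquad((z,\zeta),e)\mapsto(ze,\zeta).
\]
We identify $M^1$ with $\Phi(M^1\times\{e_1\})$. The matching sphere over an arc $c\subset\C$ is $\Phi(\gamma\times S^{n-1})$, where $\gamma\subset M^1$ is the circle lying over $c$. See~\cite{khovanov-seidel} and~\cite[Section~3.1]{solomon-yuval}. Consider the holomorphic $1$-form on $M^1$ given by
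\[
\alpha=\frac{z^{n-1}dz}{f'(\zeta)}=\frac12z^{n-2}d\zeta.
\]

\begin{lemma}\label{lem:pullback}
We have $\Phi^*\Omega=\alpha\wedge\vol_{S^{n-1}}$, and $\Phi^*\omega$ is the pullback of $\omega|_{M^1}$.
\end{lemma}

\begin{proof}
The first formula is the expression for $dz_1\wedge\cdots\wedge dz_n$ in polar coordinates. By invariance, it is enough to check the second at $e=e_1$. For $j\geq2$, reflection in $e_j^\perp$ preserves $\omega$, fixes $M^1$ and the vectors $e_k$ with $k\neq j$, and reverses $e_j$. Hence $e_j$ lies in the kernel of $\Phi^*\omega$.
\end{proof}

In particular, matching spheres are Lagrangian for every invariant $\omega$, and their phase is the argument of $\alpha$ along $\gamma$.

Near a zero of $z$, the function $\zeta$ is holomorphic in $z^2$. So the primitive of $\alpha$ vanishing there is $z^n$ times a nonvanishing holomorphic function of $z^2$. Taking an $n$th root gives a local coordinate $\xi$ on $M^1$ with
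\begin{equation}\label{eq:xi}
\alpha=d(\xi^n),\qquad z=\xi k(\xi^2),\qquad\zeta=l(\xi^2),\qquad\omega|_{M^1}=\psi(\xi)\,\tfrac i2\,d\xi\wedge d\bar\xi.
\end{equation}
Here $k,l$ are holomorphic, $k(0)\neq0$, and $\psi$ is smooth, positive and even. The map $\Xi\mapsto(k(\Xi\cdot\Xi)\,\Xi,\,l(\Xi\cdot\Xi))$, for small $\Xi\in\C^n$, is an equivariant holomorphic chart of $M^n$. In this chart, $\Phi(\xi,e)=\xi e$.

\subsection{The horizontal foliation}

The \emph{horizontal foliation} of~\cite{solomon-yuval} is the foliation of $M^1\setminus\{z=0\}$ tangent to $\ker\real\alpha$. It does not depend on $\omega$. We use the following result.

\begin{prop}[{\cite[Proposition~4.7]{solomon-yuval}}]\label{prop:SY}
Let $\gamma\subset M^1$ be the circle of a positive matching sphere. The leaves through distinct points of $\gamma\setminus\{z=0\}$ are distinct, and none of them is closed.
\end{prop}

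\section{Chains of Lagrangian spheres}\label{sec:chains}

\subsection{The slit strip}

Fix $\Lambda_*\in\cO$. Choose one of the two halves into which the zeros of $z$ cut its circle, and orient it so that $\real\alpha>0$. Integrating $\alpha$ maps this arc onto the graph of a Lipschitz function $\phi_*:[0,\ell]\to\R$ in the plane of $w=x+iy$. Let $q_0=0$ and $q_1$ be the ends of the graph. In the $w$-plane, the leaves of the horizontal foliation are the lines $x=\mathrm{const}$.

\begin{lemma}\label{lem:strip}
There are a finite set $Q\subset(0,\ell)\times\R$ of points $q=(x_q,y_q)$, signs $\epsilon_q=\pm1$, and a holomorphic map $\iota:U\to M^1\setminus\{z=0\}$, where
\[
U=\big((0,\ell)\times\R\big)\setminus\bigcup_{q\in Q}\{x=x_q,\ \epsilon_q(y-y_q)\geq0\},
\]
with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{stripa} $\iota^*\alpha=dw$, the map $\zeta\circ\iota$ is injective, and $\iota$ carries the graph of $\phi_*$ to the chosen arc.
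\item\label{stripb} Near each point $q$ of $\bar Q=Q\cup\{q_0,q_1\}$, the map $\iota$ is given by a branch of $\xi=(w-q)^{1/n}$, in the coordinate~\eqref{eq:xi} at some zero of $z$.
\item\label{stripc} Points of $\bar Q$ with different $x$ coordinates correspond to different zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the vector field with $\alpha(V)=i$. Its trajectories are the leaves, and its flow preserves $\alpha$. Define $\iota(x,\phi_*(x)+\tau)$ by flowing for time $\tau$ from the point of the arc with coordinate $x$. Then $\iota^*\alpha=dw$. Since $n\geq2$, every path escaping to infinity has infinite $|\alpha|$-length. So a trajectory that ends in finite time ends at a zero of $z$. By~\eqref{eq:xi}, finitely many leaves do so, and by Proposition~\ref{prop:SY} each meets the arc at most once. Let $Q$ consist of the corresponding values of $w$, with $\epsilon_q$ the sign of $\tau$. Thus $U$ is the domain of $\iota$. Injectivity of $\zeta\circ\iota$ is Proposition~\ref{prop:SY}, applied to both halves of the circle.

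For \ref{stripb}, intersect $U$ with a small disk about $q$. The result is a slit disk or a half disk. On it, $\iota$ agrees with a branch of $(w-q)^{1/n}$ on an open set, and hence everywhere.

Suppose \ref{stripc} fails for $q,q'$. Join them by a smooth graph in $U$ that is linear near its ends. Its image in $\C$ is a simple loop with one corner, at a root of $f$. Let $\beta\geq0$ be the interior angle there. Going once counterclockwise, the argument of the tangent vector $\dot\zeta$ increases by $\pi+\beta$, and the total change in the argument of $f$ is nonnegative. So the argument of $z^{n-2}\dot\zeta$ increases by at least $\pi$. This is impossible along a graph of bounded slope.
\end{proof}

We call the points of $Q$ \emph{obstacles}. Define $\rho>0$ on $U$ by $\iota^*\omega=\rho^{-1}dx\wedge dy$. Near $q\in\bar Q$, equation~\eqref{eq:xi} gives
\begin{equation}\label{eq:rho}
\rho=\frac{n^2|\xi|^{2n-2}}{\psi(\xi)},\qquad\xi^n=w-q.
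\end{equation}

\subsection{Graphs}

A Lipschitz function $\phi:[0,\ell]\to\R$ is \emph{admissible} if its graph joins $q_0$ to $q_1$ and
\begin{equation}\label{eq:constraint}
\epsilon_q(\phi(x_q)-y_q)\leq0,\qquad q\in Q.
\end{equation}
It \emph{touches} $q$ if $\phi(x_q)=y_q$. Its graph lies in $U\cup\bar Q$, so $\iota$ and $\Phi$ turn it into a Lagrangian integral cycle $\Lambda_\phi$. By Lemma~\ref{lem:pullback}, the phase of $\Lambda_\phi$ is $\theta=\arctan\phi'$, and $\int_{\Lambda_\phi}|\Omega|$ is $\vol(S^{n-1})$ times the length of the graph. Primes denote derivatives in $x$, and dots denote derivatives in $t$. A subscript $t$ indicates a time slice. For a function $g$, write $[g]_q=g(x_q+)-g(x_q-)$.

A path of Lagrangians with velocity $W$ moves by mean curvature if and only if $i_W\omega=-d\theta$ on each of them. For a path of graphs, $i_W\omega=-\rho^{-1}\dot\phi\,dx$. So away from $\bar Q$, mean curvature flow is the equation
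\begin{equation}\label{eq:mcf}
\dot\phi=\rho(x,\phi)\,\theta',\qquad\theta=\arctan\phi'.
\end{equation}

The touched points of $\bar Q$ cut the graph into \emph{segments}. Near an end $q$ of a segment, introduce $Y\in\R^n$ with $|Y|^n=|x-x_q|$, and set
\begin{equation}\label{eq:P}
P(Y)=\phi'(x),\qquad\bar P(Y)=\frac{\phi(x)-y_q}{x-x_q}=n\int_0^1P(\tau Y)\,\tau^{n-1}d\tau.
\end{equation}
Along the segment $\xi=|Y|\kappa(\bar P)$, where $\kappa(p)$ is a branch of $(\pm(1+ip))^{1/n}$. Hence, in the chart $\Xi$, the corresponding part of $\Lambda_\phi$ is parametrized by
\begin{equation}\label{eq:param}
Y\mapsto\kappa(\bar P(Y))\,Y.
\end{equation}
We call $\phi$ \emph{regular} if it is smooth in the interior of each segment, and at each end of each segment $P$ is smooth at $Y=0$.

\begin{lemma}\label{lem:graphs}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item\label{graphsa} If $\phi$ is regular, then $\Lambda_\phi$ is a chain, with a sphere for each segment and a double point for each touched obstacle. At a double point, $\theta_q^+-\theta_q^-=\epsilon_q[\theta]_q$.
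\item\label{graphsb} The map $\phi\mapsto\Lambda_\phi$ identifies the regular functions that touch no obstacle with $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P$ is smooth, so is $\bar P$, and~\eqref{eq:param} is a smooth embedding near $Y=0$. By Lemma~\ref{lem:strip}, each segment gives an embedded positive matching sphere, and the spheres meet only as described. Let $q$ be touched. Take $\Lambda_q^+$ to be the sphere to the right of $q$ if $\epsilon_q=1$, and to the left if $\epsilon_q=-1$. Measured on the side away from the slit, the counterclockwise angle from the segment of $\Lambda_q^-$ to that of $\Lambda_q^+$ is $\pi+\theta_q^+-\theta_q^-$. So
\[
T_q\Lambda_q^+=e^{i\beta}\,T_q\Lambda_q^-,\qquad\beta=(\pi+\theta_q^+-\theta_q^-)/n\in(0,\pi).
\]
Thus the intersection is transverse, and its Floer degree $(n\beta+\theta_q^--\theta_q^+)/\pi$ is one. This proves \ref{graphsa}.

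Conversely, parametrize the circle of a positive matching sphere so that $\xi$ is odd near a zero of $z$. By positivity, the signed $n$th root of $x-x_q=\real\xi^n$ is, up to sign, an odd local parameter of the circle. The phase is a smooth even function of it, so $P$ is smooth. Now call two positive matching spheres equivalent if they are graphs in the same strip, that is, if their arcs meet the same leaves. The equivalence classes are open, by Lemma~\ref{lem:strip}\ref{stripb}. They are path connected, since the regular functions touching no obstacle form a convex set. This proves \ref{graphsb}.
\end{proof}

Pushing the graph of a regular $\phi$ off the obstacles and smoothing it replaces each double point by the standard equivariant handle. The result lies in $\cO$ by Lemma~\ref{lem:graphs}\ref{graphsb}. The \emph{chains in $\cO$} are by definition these $\Lambda_\phi$.

\subsection{The area measure}

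A \emph{weighted graph} is a pair $(\phi,\lambda)$, where $\phi$ is admissible, $\lambda\in[0,\infty)^Q$, and $\lambda_q=0$ unless $\phi$ touches $q$. Its \emph{area measure} is the measure on $(0,\ell)$ given by
\[
v=G(x,\phi(x))\,dx+\sum_{q\in Q}\epsilon_q\lambda_q\delta_{x_q},\qquad G(x,y)=\int_{\phi_*(x)}^y\frac{d\eta}{\rho(x,\eta)}.
\]
For a sphere in $\cO$, a primitive of $v$ is, up to sign, the flat coordinate of~\cite[Theorem~1.4]{solomon-yuval}. The weights allow this coordinate to jump.

Let $B$ be the Banach space of measures on $(0,\ell)$ that are sums of an $L^1$ function and atoms at the points $x_q$, with the total variation norm $\|\cdot\|$. The \emph{total curvature} of a weighted graph is the total variation of $\theta$. It is finite when $\phi$ is regular. For $K$ at least the Lipschitz constant of $\phi_*$, let $R_K$ be the region between the smallest and the largest admissible $K$-Lipschitz functions. It is a compact subset of $U\cup\bar Q$, on which $\rho$ is bounded.

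\begin{lemma}\label{lem:area}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item\label{areaa} The area measures of $K$-Lipschitz weighted graphs lie in $B$, and those with weights at most a given constant form a compact set. For such graphs, convergence in $B$ is equivalent to uniform convergence of $\phi$ together with convergence of $\lambda$. It implies convergence of $\Lambda_\phi$ in the flat norm.
\item\label{areab} For two weighted graphs, $v-\tilde v$ is nonnegative on $\{\phi>\tilde\phi\}$, nonpositive on $\{\phi<\tilde\phi\}$, and purely atomic on $\{\phi=\tilde\phi\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:rho}, on $R_K$ we have $\rho^{-1}\leq C\sum_{q\in\bar Q}|x-x_q|^{1/n-1}|y-y_q|^{1/n-1}$. Hence
\begin{equation}\label{eq:G}
|G(x,y)-G(x,\tilde y)|\leq C|y-\tilde y|^{1/n}\sum_{q\in\bar Q}|x-x_q|^{1/n-1}
\end{equation}
on $R_K$. So $(\phi,\lambda)\mapsto v$ is continuous. It is injective, and when the weights are bounded its domain is compact by the Arzel\`a-Ascoli theorem. The region between two graphs sweeps out an $(n+1)$-chain with boundary $\Lambda_\phi-\Lambda_{\tilde\phi}$ and mass at most $C\|v-\tilde v\|$. This proves \ref{areaa}.

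For \ref{areab}, note that $G$ is increasing in $y$. Moreover, if $\phi(x)>\tilde\phi(x)$, then at $x$ the function $\phi$ touches no obstacle of negative sign, and $\tilde\phi$ touches none of positive sign. So $v(\{x\})\geq0\geq\tilde v(\{x\})$.
\end{proof}

\section{The flow}

\subsection{Comparison}\label{sec:comparison}

Equation~\eqref{eq:mcf} says that $\partial_tG(x,\phi)=\theta'$. Joyce's rule for the weights says that $\epsilon_q\dot\lambda_q=[\theta]_q$. These are the absolutely continuous part and the atomic part of a single equation.

\begin{dfn}\label{dfn:flow}
A \emph{flow with surgeries} is a family of weighted graphs $(\phi_t,\lambda(t))$, $t\geq0$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\phi$ and $\lambda$ are continuous, and $\phi'$ is bounded on bounded time intervals.
\item $\phi$ is smooth where $t>0$ and $(x,\phi)\notin\bar Q$. The total curvature is locally bounded in $t$ outside a discrete set of times.
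\item In the sense of distributions on $(0,\ell)\times(0,\infty)$,
\begin{equation}\label{eq:weak}
\dot v=\theta'.
\end{equation}
\end{enumerate}
We write $\Lambda_t=\Lambda_{\phi_t}$.
\end{dfn}

\begin{rem}\label{rem:classical}
Consider a continuous family of weighted chains in $\cO$, with phase bounded away from $\pm\pi/2$, that evolves as in Theorem~\ref{thm:flow}\ref{flowb} outside a discrete set of times. At those times, allow any weighted graph. Then~\eqref{eq:weak} holds between the exceptional times, and by continuity it holds across them. So the uniqueness in Theorem~\ref{thm:flow} applies to every such family. In particular, our flow agrees with the classical flow of $\Lambda_0$ as long as the latter exists.
\end{rem}

\begin{lemma}\label{lem:accretive}
For two weighted graphs of finite total curvature and any $h>0$,
\[
\|(v-\tilde v)_+\|\leq\big\|\big(v-\tilde v-h(\theta-\tilde\theta)'\big)_+\big\|.
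\]
\end{lemma}

\begin{proof}
Write $g=\phi-\tilde\phi$ and $\mu=v-\tilde v$. Choose a Lipschitz function $\chi:[0,\ell]\to[0,1]$ that equals $1$ at the positive atoms of $\mu$, and vanishes at the negative atoms and at $0,\ell$. Set
\[
\chi_\delta=\min\{1,(g/\delta+\chi)_+\}.
\]
This function is Lipschitz and vanishes at $0,\ell$. As $\delta\to0$, it tends to $1$ where $g>0$, to $0$ where $g<0$, and to $\chi$ where $g=0$. By Lemma~\ref{lem:area}\ref{areab}, $\int\chi_\delta\,d\mu\to\|\mu_+\|$.

Almost everywhere, either $\chi_\delta'=0$, or $|g|<\delta$ and $\chi_\delta'=g'/\delta+\chi'$. Since $(\theta-\tilde\theta)g'\geq0$, we get
\[
\int\chi_\delta\,d(\theta-\tilde\theta)=-\int(\theta-\tilde\theta)\chi_\delta'\,dx\leq\int_{\{|g|<\delta\}}|\theta-\tilde\theta|\,|\chi'|\,dx.
\]
The right side tends to zero, because $\theta=\tilde\theta$ almost everywhere on $\{g=0\}$. Finally, the right side of the claimed inequality is at least $\int\chi_\delta\,d\mu-h\int\chi_\delta\,d(\theta-\tilde\theta)$.
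\end{proof}

\begin{prop}\label{prop:comparison}
Let $v_t,\tilde v_t$ be the area measures of two families of weighted graphs of finite total curvature. Suppose they are locally Lipschitz and almost everywhere differentiable as maps to $B$, and
\[
\dot v\leq\theta',\qquad\dot{\tilde v}\geq\tilde\theta'
\]
for almost every $t$. Then $\|(v_t-\tilde v_t)_+\|$ is nonincreasing. The same conclusion holds for any two flows with surgeries.
\end{prop}

\begin{proof}
The function $N(t)=\|(v_t-\tilde v_t)_+\|$ is locally Lipschitz. For almost every $t$,
\[
v_{t-h}-\tilde v_{t-h}\geq v_t-\tilde v_t-h(\theta_t-\tilde\theta_t)'+o(h),
\]
where the error is measured in $B$. Lemma~\ref{lem:accretive} gives $N(t-h)\geq N(t)-o(h)$. So $\dot N\leq0$ almost everywhere.

For a flow with surgeries, consider a time interval on which the total curvature is bounded. There $t\mapsto\theta_t'$ is a bounded measurable map to the separable space $B$, and by~\eqref{eq:weak} its Bochner integral is $v$. So the first part applies outside a discrete set of times. By Lemma~\ref{lem:area}\ref{areaa}, $N$ is continuous at all times.
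\end{proof}

Thus flows with surgeries preserve order and do not increase distances in $B$. In particular, each is determined by its initial value.

\subsection{Existence}\label{sec:existence}

Let $A$ be the convex function with $A(0)=0$ and derivative $\arctan$, and set $E(\phi)=\int_0^\ell A(\phi')\,dx$.

\begin{lemma}\label{lem:step}
Let $(\phi^0,\lambda^0)$ be a weighted graph and $h>0$. There is a weighted graph $(\phi^1,\lambda^1)$ with
\begin{equation}\label{eq:step}
v^1-h(\theta^1)'=v^0.
\end{equation}
For every convex $C^1$ function $F$, it satisfies $\int F((\phi^1)')\,dx\leq\int F((\phi^0)')\,dx$. In particular, any closed interval containing the slopes of $\phi^0$ contains those of $\phi^1$.
\end{lemma}

\begin{proof}
Let $K$ bound the slopes of $\phi^0$ and $\phi_*$. For the moment, modify $\arctan$ outside $[-K,K]$ to be affine with positive slope, and change $A$ and the definition of $\theta$ accordingly. Modify $G(x,\cdot)$ outside $R_K$ to be continuous with slope $1$. Let $\Gamma(x,y)=\int_{\phi_*(x)}^yG(x,\eta)\,d\eta\geq0$. By~\eqref{eq:G}, the functional
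\[
\phi\mapsto\int_0^\ell\big(hA(\phi')+\Gamma(x,\phi)\big)dx-\int\phi\,dv^0
\]
is continuous on $H^1(0,\ell)$. On the closed convex set defined by the boundary values and~\eqref{eq:constraint}, it is convex and coercive. Let $\phi^1$ be a minimizer. The first variation vanishes on test functions that are zero at the touched obstacles. So it equals $-\sum\epsilon_q\lambda_q^1\delta_{x_q}$, summed over the touched obstacles, and one-sided variations show that $\lambda^1_q\geq0$. This is~\eqref{eq:step} for the modified functions. In particular, $(\phi^1)'$ has bounded variation.

The proof of Lemma~\ref{lem:area}\ref{areab} applies to the modified $G$. By~\eqref{eq:step}, then, $\phi^1$ is convex on each component of $\{\phi^1>\phi^0\}$ and concave on each component of $\{\phi^1<\phi^0\}$. Writing $p^j=(\phi^j)'$, on any such component we have
\[
\int\big(F(p^0)-F(p^1)\big)dx\geq\int F'(p^1)(p^0-p^1)\,dx=\int(\phi^1-\phi^0)\,d\big(F'(p^1)\big)\geq0.
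\]
Elsewhere $p^0=p^1$ almost everywhere. This proves the inequality. Taking $F$ to be the squared distance to an interval gives the last assertion. So $\phi^1$ is $K$-Lipschitz, its graph lies in $R_K$, and the modifications are immaterial.
\end{proof}

\begin{prop}\label{prop:existence}
Every weighted graph of finite total curvature is the initial value of a flow with surgeries. Along the flow, the total curvature is at most its initial value, and $\int F(\phi_t')\,dx$ is nonincreasing for every convex $C^1$ function $F$.
\end{prop}

\begin{proof}
Let $V$ be the initial total curvature, and let $K$ bound the initial slope and that of $\phi_*$. Iterate Lemma~\ref{lem:step} to obtain $K$-Lipschitz weighted graphs $(\phi^k,\lambda^k)$, $k\geq0$. Applying Lemma~\ref{lem:accretive} in both orders gives
\[
\|v^1-v^0\|\leq h\|(\theta^0)'\|=hV,\qquad\|v^{k+1}-v^k\|\leq\|v^k-v^{k-1}\|.
\]
By~\eqref{eq:step}, each $\phi^k$ has total curvature at most $V$.

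Assign $(\phi^k,\lambda^k)$ to the times $kh\leq t<(k+1)h$, and let $h\to0$. By Lemma~\ref{lem:area}\ref{areaa} and the Arzel\`a-Ascoli theorem, a subsequence converges, locally uniformly in $t$, to a family of weighted graphs whose area measure is Lipschitz in $t$. By Helly's theorem, the slopes converge in $L^1$ at every time. Hence~\eqref{eq:weak}, the bound on total curvature, and the monotonicity of $\int F(\phi_t')\,dx$ pass to the limit.

It remains to prove smoothness. Let $c^{-1}=\sup_{R_K}\rho$. By Lemma~\ref{lem:area}\ref{areab}, equation~\eqref{eq:step} and the convexity of $A$,
\begin{align*}
c\int(\phi^{k+1}-\phi^k)^2dx&\leq\int(\phi^{k+1}-\phi^k)\,d(v^{k+1}-v^k)\\
&=-h\int\theta^{k+1}(\phi^{k+1}-\phi^k)'dx\leq h\big(E(\phi^k)-E(\phi^{k+1})\big).
\end{align*}
Summing over $k$ shows that $\dot\phi\in L^2$ in the limit. Since $\phi$ is Lipschitz in $x$, it is H\"older in $t$. Near a point where $t>0$ and $(x,\phi)\notin\bar Q$, the measure $v$ has no atom and $G$ is smooth. So~\eqref{eq:weak} becomes~\eqref{eq:mcf} there. It follows that $p=\phi'$ has $p'\in L^2_{\mathrm{loc}}$ and is a bounded weak solution of
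\begin{equation}\label{eq:slope}
\dot p=\Big(\frac{\rho(x,\phi)}{1+p^2}\,p'\Big)'.
\end{equation}
The coefficient is locally bounded between positive constants. By the De Giorgi-Nash theorem, $p$ is H\"older continuous. Then $\phi$ is smooth by the interior Schauder estimates. See~\cite[Chapters III-IV]{LSU} for these results.
\end{proof}

\subsection{Regularity at the poles}\label{sec:regularity}

Equation~\eqref{eq:slope} degenerates at the ends of the segments. The substitution~\eqref{eq:P} removes the degeneracy.

\begin{lemma}\label{lem:pole}
Suppose a flow with surgeries touches $q\in\bar Q$ throughout an open time interval $I$. For each segment ending at $q$, the function $P(Y,t)$ is smooth on $\{|Y|<r_0\}\times I$. The radius $r_0$ and the bounds on the derivatives of $P$ depend only on $\rho$, on a bound for $|\phi'|$, and on the distance from $t$ to $\partial I$.
\end{lemma}

\begin{proof}
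Choose $r_0$ so that~\eqref{eq:rho} applies, and no other $x_{q'}$ lies in the range considered. With $r=|Y|$, we have $\partial_x=\pm n^{-1}r^{1-n}\partial_r$. So for $Y\neq0$, equation~\eqref{eq:slope} reads
\begin{equation}\label{eq:radial}
\dot P=\diver(b\nabla P),\qquad b=\frac{(1+\bar P^2)^{1-1/n}}{(1+P^2)\,\psi\big(r\kappa(\bar P)\big)}.
\end{equation}
Since $\psi$ is even, $b$ is a smooth function of $(Y,P,\bar P)$. It lies between positive constants.

As $n\geq2$, there are cutoff functions $\eta_j(Y)$ that vanish near $0$, tend to $1$ elsewhere, and satisfy $\int|\nabla\eta_j|^2\to0$. Test~\eqref{eq:radial} against $P\eta_j^2\eta^2$, where $\eta$ is a fixed cutoff function in space and time. Since $P$ is bounded, this shows that $\nabla P\in L^2_{\mathrm{loc}}$ across $Y=0$. The same functions $\eta_j$ then show that $P$ is a weak solution on the whole ball.

By the De Giorgi-Nash theorem, $P$ is H\"older continuous. By~\eqref{eq:P}, every parabolic H\"older norm of $\bar P$ on a cylinder centered at $Y=0$ is bounded by the same norm of $P$. Thus $b$ is as regular as $P$. The Schauder estimates for equations in divergence form~\cite[Chapter~IV]{lieberman} gain one derivative at each step, and the lemma follows.
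\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
The sphere $\Lambda_0$, with zero weights, has finite total curvature. So existence and uniqueness follow from Propositions~\ref{prop:existence} and~\ref{prop:comparison}. Continuity in \ref{flowa} follows from Lemma~\ref{lem:area}\ref{areaa}. For the monotonicity, apply Proposition~\ref{prop:existence} with $F(p)=\sqrt{1+p^2}$, and with $F$ the squared distance to an interval.

For $q\in Q$, let $T_q\subset(0,\infty)$ be the closed set of times at which $\phi_t$ touches $q$. Define
\[
\Sigma=\bigcup_{q\in Q}\partial T_q.
\]
This set is closed and nowhere dense. On a component of its complement, the set of touched obstacles is constant. By Lemma~\ref{lem:pole}, $\phi_t$ is regular there, and the parametrizations~\eqref{eq:param} are smooth in $(Y,t)$. By Lemma~\ref{lem:graphs}, $\Lambda_t$ is a chain in $\cO$. Its spheres move by mean curvature away from their poles by~\eqref{eq:mcf}, and hence everywhere. The atomic part of~\eqref{eq:weak} is $\dot\lambda_q=\epsilon_q[\theta]_q=\theta_q^+-\theta_q^-$. This proves \ref{flowb}.

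Let $t_0\in\partial T_q$. For $t\notin T_q$, we have $\lambda_q(t)=0$, and the part of $\Lambda_t$ over $x=x_q$ near $q$ is an $(n-1)$-sphere. By continuity, $\lambda_q(t_0)=0$, and this sphere shrinks to a point as $t\to t_0$. This proves \ref{flowc}.
\end{proof}

\begin{rem}
The flow stays in the compact set swept out by $R_K$, which depends only on $\Lambda_0$ and $\Omega$. So it is the usual mean curvature flow as soon as $\Omega$ has constant norm near this set. No completeness assumption is needed.
\end{rem}

\subsection{The limit}\label{sec:limit}

Call an admissible function \emph{taut} if it is linear on each segment and $\epsilon_q[\phi']_q\geq0$ at each touched obstacle. By Lemma~\ref{lem:graphs}, taut functions correspond to chains of special Lagrangians in $\cO$ satisfying~\eqref{eq:HN}.

\begin{lemma}\label{lem:taut}
There is a unique taut function $\phi_\infty$. It minimizes $\int F(\phi')\,dx$ among admissible functions, for every convex $C^1$ function $F$. If $\phi$ is admissible and $K$-Lipschitz, then $\phi_\infty$ is $K$-Lipschitz, and
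\begin{equation}\label{eq:gap}
E(\phi)-E(\phi_\infty)\geq\frac{1}{2(1+K^2)}\int(\phi'-\phi_\infty')^2dx.
\end{equation}
\end{lemma}

\begin{proof}
The minimizer of $\int(\phi')^2dx$, subject to the boundary values and~\eqref{eq:constraint}, is taut. If $\phi_\infty$ is any taut function and $\phi$ is admissible, then
\[
\int F'(\phi_\infty')(\phi-\phi_\infty)'dx=-\sum_q[F'(\phi_\infty')]_q\,(\phi(x_q)-y_q)\geq0,
\]
where the sum runs over the obstacles touched by $\phi_\infty$. The minimizing property follows by convexity, and uniqueness follows by taking $F(p)=p^2$. Taking $F(p)=\dist(p,[-K,K])^2$ gives the Lipschitz bound. Finally, $A''\geq(1+K^2)^{-1}$ on $[-K,K]$, which gives~\eqref{eq:gap}.
\end{proof}

For a weighted graph, define
\[
\mathcal C(v)=\int_0^\ell\int_{\phi_\infty(x)}^{\phi(x)}\frac{y-\phi_\infty(x)}{\rho(x,y)}\,dy\,dx+\sum_{q\in Q}\epsilon_q\lambda_q\big(y_q-\phi_\infty(x_q)\big).
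\]
Both terms are nonnegative. On $\cO$, this is a multiple of the functional of~\cite{solomon} plus an affine function of the flat coordinate.

\begin{prop}\label{prop:decay}
The flow of Proposition~\ref{prop:existence} satisfies
\[
E(\phi_t)-E(\phi_\infty)\leq\mathcal C(v_0)/t.
\]
\end{prop}

\begin{proof}
Return to the discrete scheme. We claim that
\begin{equation}\label{eq:subgradient}
\mathcal C(v^{k+1})-\mathcal C(v^k)\leq\int(\phi^{k+1}-\phi_\infty)\,d(v^{k+1}-v^k).
\end{equation}
For the absolutely continuous parts, this holds because $y-\phi_\infty(x)$ increases with $y$. The contribution of $q$ to the left side minus its contribution to the right side is
\[
\epsilon_q(\lambda_q^{k+1}-\lambda_q^k)\big(y_q-\phi^{k+1}(x_q)\big)=-\lambda_q^k\,\epsilon_q\big(y_q-\phi^{k+1}(x_q)\big)\leq0.
\]
This proves the claim. By~\eqref{eq:step} and the convexity of $A$, the right side of~\eqref{eq:subgradient} equals
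\[
-h\int\theta^{k+1}(\phi^{k+1}-\phi_\infty)'dx\leq-h\big(E(\phi^{k+1})-E(\phi_\infty)\big).
\]
Sum over $k$. Since $\mathcal C\geq0$ and $E(\phi^k)$ is nonincreasing, we obtain $kh(E(\phi^k)-E(\phi_\infty))\leq\mathcal C(v^0)$. Now let $h\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:taut}, $\Lambda_\infty=\Lambda_{\phi_\infty}$ is the unique chain with the stated properties. By~\eqref{eq:gap} and Proposition~\ref{prop:decay},
\begin{equation}\label{eq:rate}
\|\phi_t'-\phi_\infty'\|_{L^2}\leq Ct^{-1/2}.
\end{equation}
So $\phi_t\to\phi_\infty$ uniformly. Applying Lemma~\ref{lem:area}\ref{areaa} with zero weights shows that $\Lambda_t\to\Lambda_\infty$ in the flat norm. An obstacle not touched by $\phi_\infty$ stays at a positive distance from the graph of $\phi_t$ for large $t$.

Let $q$ be touched by $\phi_\infty$. Let $\chi$ be a tent function with $\chi(x_q)=1$, supported in a small interval about $x_q$. The absolutely continuous part of $v_t$ is bounded, by~\eqref{eq:G}. So~\eqref{eq:weak} and~\eqref{eq:rate} give, for large $t$,
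\[
\epsilon_q\lambda_q(t)=-\int_0^t\!\!\int\theta\chi'\,dx\,d\tau+O(1)=[\arctan\phi_\infty']_q\,t+O(\sqrt t).
\]
This is the asserted formula for the weights.

If the inequalities~\eqref{eq:HN} are strict, these weights are positive for large $t$. Then $\phi_t$ eventually touches exactly the same obstacles as $\phi_\infty$, and $\Sigma$ is bounded. The interior estimates and Lemma~\ref{lem:pole} bound all derivatives of each sphere, uniformly for large $t$. Hence the convergence is smooth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:TY}]
We may assume $\Lambda_0$ is not special. For small $t_1>0$, no obstacle is touched up to time $t_1$. By the strong maximum principle for~\eqref{eq:slope} and~\eqref{eq:radial}, the phase at time $t_1$ takes values in a compact subinterval of $(\min\theta_0,\max\theta_0)$. Also, the length of the graph has derivative $-\int\rho\cos\theta\,(\theta')^2dx$, so it has strictly decreased by time $t_1$. By Proposition~\ref{prop:existence} and Lemma~\ref{lem:taut}, both statements persist for $t_1\leq t\leq\infty$.

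Suppose $\phi_t$ touches $q\in Q$ for some such $t$. There is a regular function touching $q$ and no other obstacle. It gives a chain $\Lambda'\cup\Lambda''$ in $\cO$ with
\[
Z(\Lambda')=\vol(S^{n-1})(q-q_0),\qquad Z(\Lambda'')=\vol(S^{n-1})(q_1-q).
\]
The slopes of the chords $q_0q$ and $qq_1$ are averages of $\phi_t'$, and the sum of their lengths is at most the length of the graph of $\phi_t$. So this chain violates both hypotheses. Therefore $\Sigma$ is empty and $\Lambda_\infty$ is a single sphere. Theorem~\ref{thm:limit} completes the proof.
\end{proof}

\subsection{Singular times}\label{sec:times}

The idea of the next proof is that, along a monotone path, a shift in time is dominated by a shift of the parameter.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $(\phi^s)$ be the graphs of a smooth path in $\cO$, with area measures $v^s_0$ and phases $\theta^s_0$. The Hamiltonians of the path are invariant and satisfy
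\[
-H_s'\,dx=\rho^{-1}\partial_s\phi^s\,dx=\partial_sv_0^s.
\]
Given a sphere in $\cO$ with graph $\phi$, take $\phi^s=\phi+s\eta$ for small $|s|$. Here $\eta$ is smooth and positive on $(0,\ell)$, and equals $x$ near $0$ and $\ell-x$ near $\ell$. The $\phi^s$ are regular and touch no obstacle. The derivative $H_s'$ does not vanish in $(0,\ell)$. By~\eqref{eq:rho}, $|\partial_rH_s|$ is comparable to $r=|Y|$ near each pole. So this path is monotone.

Now let $(\Lambda^s)$ be any monotone path. It is enough to consider $s$ in a compact interval $S$. The poles are critical points of every invariant function, so $H_s$ has no others. Reversing $s$ if necessary, we have $\partial_sv_0^s>0$. Near the poles, $\theta_0^s$ and $H_s$ are smooth even functions of $r$, and $\partial_r^2H_s\neq0$. Hence, for some constant $L$,
\[
|(\theta_0^s)'|\leq L\,\partial_sv_0^s,\qquad s\in S.
\]
Thus $\tau\mapsto v_0^{s+L\tau}$ is a supersolution of~\eqref{eq:weak}, and $\tau\mapsto v_0^{s-L\tau}$ is a subsolution. Let $v_t^s$ be the flow starting from $v_0^s$. Proposition~\ref{prop:comparison} gives $v_0^{s-Lh}\leq v_h^s\leq v_0^{s+Lh}$ for $h\geq0$. Applying it once more gives
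\begin{equation}\label{eq:sandwich}
v_t^{s-Lh}\leq v_{t+h}^s\leq v_t^{s+Lh},\qquad t,h\geq0.
\end{equation}
Each inequality holds whenever its parameters lie in $S$. Likewise, $v_t^s$ is nondecreasing in $s$. An inequality between area measures implies the same inequality between graphs.

Fix an obstacle $q$ with $\epsilon_q=1$. The other sign is handled symmetrically. Define
\[
\sigma(t)=\inf\big(\{s\in S:\phi_t^s\text{ touches }q\}\cup\{\max S\}\big).
\]
By monotonicity in $s$ and~\eqref{eq:constraint}, $\phi_t^s$ touches $q$ if $s>\sigma(t)$, and does not if $s<\sigma(t)$. Suppose $\phi_t^s$ touches $q$ and $s+Lh\in S$. By~\eqref{eq:sandwich}, $\phi_{t+h}^{s+Lh}$ touches $q$, and so does $\phi_{t-h}^{s+Lh}$ if $t\geq h$. Therefore $\sigma$ is $L$-Lipschitz.

Let $s$ be interior to $S$. If $\sigma(t_0)\neq s$, then whether $\phi_t^s$ touches $q$ is independent of $t$ near $t_0$. So the set $\partial T_q$ of the flow starting from $\Lambda^s$ is contained in $\sigma^{-1}(s)$. The area formula for Lipschitz functions of one variable gives
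\[
\int_S\#\{t\in[0,T]:\sigma(t)=s\}\,ds=\int_0^T|\dot\sigma|\,dt\leq LT.
\]
Hence $\partial T_q\cap[0,T]$ is finite for almost every $s$. Take all $q\in Q$ and all positive integers $T$. The last assertion follows from Theorem~\ref{thm:limit}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:open}]
Say $\epsilon_q=1$. For large $K$ and small $r$, there is a piecewise linear admissible function $\phi_0$, with Lipschitz constant $K$, that touches only $q$ and equals $y_q+K|x-x_q|$ on $I=[x_q-r,x_q+r]$. Take $r$ so small that $I$ contains no other $x_{q'}$. Consider the flow starting from $(\phi_0,0)$. Since $\phi_t$ is admissible and $K$-Lipschitz, $\phi_t\leq\phi_0$ on $I$. Let $\chi$ be the tent function of height one on $I$. Then
\[
\lambda_q(t)\geq\int\chi\,d(v_t-v_0)=-\int_0^t\!\!\int\theta\chi'\,dx\,d\tau=2t\arctan K+o(t),
\]
because $\theta_t\to\theta_0$ in $L^1$ by Helly's theorem. So $\lambda_q(t_1)>0$ for some $t_1$.

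Smoothing $\phi_0$ and pushing it off $q$ gives spheres in $\cO$ whose area measures tend to $v_0$ in $B$. By Proposition~\ref{prop:comparison}, every sphere whose area measure is close enough to $v_0$ also has $\lambda_q(t_1)>0$. These spheres form a nonempty open set, and their flows pinch a neck at $q$ before time $t_1$. If $\phi_\infty$ does not touch $q$, then by Theorem~\ref{thm:limit} neither do these flows at large times.
\end{proof}

\end{document}
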